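\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cbarone}{\overline{c}_{1}^{2}}
\newcommand{\cbartwo}{\overline{c}_{2}}

\title[Double points over a number field]
{Line arrangements over a number field\\ have quadratically many double points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

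\begin{abstract}
We prove that an arrangement of \(n\) lines over a fixed number field \(K\),
with maximal multiplicity \(m\), has at least \(c_Kn(n-m)\) double points once
\(n\) is large. Nothing is assumed about heights or multiplicities. In
particular, apart from pencils, only finitely many combinatorial types of
arrangements without double points are defined over \(K\). This settles, over
each number field, the conjecture that all large arrangements of this kind are
Fermat arrangements. The main step is a Sylvester--Gallai theorem for
translation-invariant random arrangements in the \(p\)-adic plane.
\end{abstract}

\maketitle

\section{Introduction}

Consider an arrangement of \(n\) lines in \(\PP^2_\CC\), with \(t_r\) points of
multiplicity \(r\) and maximal multiplicity \(m\). Its logarithmic Chern
numbers are
\[
 \cbarone=9-5n+\sum_r(3r-4)t_r,\qquad \cbartwo=3-2n+\sum_r(r-1)t_r .
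\]
For \(m\le n-2\), Hirzebruch's inequality~\cite{Hirzebruch} can be written as
\[
 8\cbartwo-3\cbarone\ge t_2-3 .
\]
A slope close to Sommese's bound \(8/3\)~\cite{Sommese} therefore requires few
double points, and the record holders of the subject have none. This is true
of the dual Hesse arrangement, of slope \(8/3\), and of the Wiman arrangement,
which has the smallest known linear Harbourne constant~\cite{Bauer}. It is also
true of the arrangement of slope \(14/5\) that Naskr\k{e}cki and
Pokora~\cite{NP} found on the Schur quartic, over \(\QQ(\sqrt{-3})\).

In the plane, the only known arrangements with \(t_2=0\) are the pencils, the
Klein and Wiman arrangements, and the Fermat arrangements
\((x^k-y^k)(y^k-z^k)(z^k-x^k)=0\), \(k\ge3\). The following is a folklore
question; see \cite{Bauer}, \cite[Open Problem~1.1.6]{Harbourne}
and~\cite[Conjecture~1]{CohenLines}.

\begin{problem}\label{prob}
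Is every sufficiently large complex line arrangement without double points a
pencil or a Fermat arrangement?
\end{problem}

A Fermat arrangement needs the \(k\)-th roots of unity. Over a fixed number
field, Problem~\ref{prob} thus asks whether the number of lines is bounded
outside the pencils. We prove this in a strong quantitative form.

\begin{theorem}\label{thm:main}
Let \(K\) be a number field, or more generally a finitely generated subfield of
\(\CC\). There are \(c_K>0\) and \(n_K\) such that every arrangement of
\(n\ge n_K\) lines, each defined over \(K\), satisfies
\[
 t_2\ge c_K\,n(n-m).
\]
\end{theorem}

\begin{corollary}
Apart from pencils, only finitely many combinatorial types of arrangements
without double points are realizable over \(K\). Every large arrangement over
\(K\) satisfies \(t_2\ge c_K\cbartwo\).
\end{corollary}

The second assertion holds because \(\cbartwo\le n(n-m)\). The order of
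magnitude in Theorem~\ref{thm:main} is optimal, since there are at most
\(n(n-m)+1\) singular points in all. The theorem fails over \(\RR\),
\(\overline\QQ\) and \(\QQ_p\): the lines dual to a finite subgroup of an
elliptic curve have \(m\le3\) and \(t_2\le n\).

The proof embeds \(K\) in \(\QQ_p\) and examines the arrangement at the
smallest \(p\)-adic scale. Either a cubic curve appears, and Merel's theorem
excludes it, or there is a limit object, which the next theorem excludes.

\begin{theorem}\label{thm:stationary}
Let \(\Omega\) be a random set of lines in \(\QQ_p^2\) whose law is invariant
under translations, and such that the expected number of lines meeting
\(\ZZ_p^2\) is finite. If almost surely no point lies on exactly two lines of
\(\Omega\), then almost surely all lines of \(\Omega\) are parallel.
\end{theorem}

A randomly translated triangular lattice shows that the real analogue is false.

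Let us compare with earlier work. Over \(\RR\), Green and Tao~\cite{GreenTao}
described the large arrangements with \(O(n)\) double points, starting from
Euler's formula, which is not available for a totally imaginary field. Over
\(\CC\), Cohen~\cite{CohenCurves} solved Problem~\ref{prob} when most of the
dual points lie on a curve of low degree. The recent preprint~\cite{Triples}
finds a cubic in planar sets with quadratically many collinear triples and
boundedly many points on a line. We make neither assumption, and we do not use
these results. In particular we have to deal with lattice-like configurations,
which have many triple points and are close to no curve. To our knowledge, even
the finiteness statement was open for \(K=\QQ(\sqrt{-3})\).

Several ideas come from elsewhere. The rigidity of configurations with many
triples goes back to Dvir, Garg, Oliveira and Solymosi~\cite{DGOS}, and Currier,
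Solymosi and Yu~\cite{CSY} applied it inside small cells. The ordering argument
that ends Section~\ref{sec:boundary} is a density version of an idea
in~\cite{CohenLines}. Section~\ref{sec:limit} is in the spirit of Hochman's
multiscale entropy method~\cite{Hochman}, and Section~\ref{sec:stationary} is
guided by Kallenberg's lattice example of a stationary line
process~\cite{Kallenberg}. The passage from grids to cubics is that
of~\cite{ElekesSzabo,GreenTao}.

Our constants are ineffective and depend on \(K\), so Problem~\ref{prob} remains
open over \(\CC\); see Section~\ref{sec:questions}.

\section{Setup}\label{sec:setup}

\subsection{Conventions and quoted results}

We argue by contradiction along sequences and pass to ultraproducts. We write
\(A\lesssim B\) if \(A\le CB\) for a standard constant \(C\), and \(o(B)\) for
an infinitesimal multiple of \(B\). Given an unbounded size parameter \(n\), an
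internal set \(Y\) of \(j\)-tuples has measure \(\operatorname{st}(|Y|/n^j)\).
This extends to the countably additive Loeb measure. A set is \emph{dense} if
it is internal and has positive measure. We use Fubini's theorem freely, and we
replace measurable sets and countably valued functions by internal ones, up to
null sets.

\begin{theorem}[Balog--Szemer\'edi--Gowers, Ruzsa, Freiman; see~\cite{TaoVu}]
\label{thm:freiman}
Let \(A,B\) be sets of size \(\lesssim n\) in a torsion-free abelian group, and
let \(Y\subset A\times B\) be dense with
\(|\{a+b:(a,b)\in Y\}|\lesssim n\). Then there are \(A'\subset A\) and
\(B'\subset B\) such that \(Y\cap(A'\times B')\) is dense and the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Boundedly many translates of \(B'-B'\) cover \(A'\).
\item Boundedly many translates of a progression
\(P=\{\sum_{i=1}^rx_ig_i:|x_i|\le N_i\}\) cover \(A'\) and \(B'\). Here \(r\) is
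standard, \(|P|\lesssim n\), all \(N_i\) are unbounded, and \(\sum x_ig_i\ne0\)
for every non-zero integer vector with \(|x_i|\lesssim N_i\).
\end{enumerate}
\end{theorem}

The last two conditions are obtained by taking \(r\) minimal.

\begin{theorem}[Dvir--Saraf--Wigderson, \cite{DSW}]\label{thm:dsw}
Suppose that, in a finite set of points of a complex projective space, every
point is joined to at least a proportion \(\delta\) of the others by lines
containing a third point of the set. Then the set spans a space of dimension
\(O(1/\delta)\).
\end{theorem}

This also holds over \(\QQ_p\), which embeds in \(\CC\) as a field.

\subsection{Lines in the \(p\)-adic plane}

We write a line \(u\subset\QQ_p^2\) as \(\theta_u\cdot x+q_u=0\), where
\(\theta_u=(1,s)\) with \(s\in\ZZ_p\), or \(\theta_u=(s,1)\) with
\(s\in p\ZZ_p\). We call \(\theta_u\) its \emph{direction} and
\(\theta_u\bmod p\) its \emph{residue direction}. The \emph{angle} of two lines
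is \(|\det(\theta_u,\theta_v)|\), and they are \emph{separated} if it is \(1\).
Any three distinct directions become pairwise separated after a linear change
of coordinates, which may be taken from a countable list.

For \(R\in p^\ZZ\), let \(B_R\) be the ball of radius \(R\) about the origin.
The advantage of \(\QQ_p\) is that two separated lines which meet a ball cross
inside that ball.

\begin{lemma}\label{lem:count}
Suppose that a ball contains \(t\) points, each lying on three lines with three
fixed distinct residue directions. Then every line meeting the ball is
separated from at least \(\sqrt t\) of these lines, and crosses them in the ball.
\end{lemma}

\begin{proof}
The sizes of any two of the three classes have product at least \(t\). So two
classes have at least \(\sqrt t\) lines, and any line is separated from one of
them.
\end{proof}

A \emph{stationary arrangement} is a random set \(\Omega\) of lines, possibly
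labelled, as in the first sentence of Theorem~\ref{thm:stationary}. Let
\(\Omega_R\) be the set of its lines meeting \(B_R\). The \(B_R\) are increasing
subgroups, so averages over them form a reverse martingale. They converge almost
surely and in \(L^1\), and they satisfy the maximal inequality.

A line of \(\Omega_R\) meets \(R\) of the \(R^2\) unit balls in \(B_R\). Hence,
if \(\Omega\) is ergodic, \(|\Omega_R|/R\) tends to a constant, the
\emph{intensity}. Applying this to sub-balls, we see that the labels and the
rescaled terms \(q_u\) equidistribute, in probability, to the product of a fixed
measure with Haar measure on \(\ZZ_p\). The number of pairs of lines crossing in
\(B_1\) is integrable, because its averages are at most \(|\Omega_R|^2/R^2\).
Thus a local event of small probability affects few of the pairs crossing in
\(B_R\).

\section{A boundary effect for linear relations}\label{sec:boundary}

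In this section we show that third points cannot always be supplied by linear
relations with standard coefficients.

Fix a countable field \(k\subset\QQ_p\), a standard integer \(D\), and an open
set \(O\) of linear maps \(\QQ_p^2\to\QQ_p^{D-2}\). Let \(X\subset U\) be
measurable subsets of an internal set of \(n\) pairwise non-proportional vectors
in \({}^*\QQ_p^D\), with \(n\) unbounded. We assume that each \(u\in U\) is
bounded and that the pair \(\theta(u)\) of its first two coordinates is not
infinitesimal. It determines the residue direction of \(u\). A pair
\((x,u)\in X\times U\) is \emph{good} if the standard parts of \(x\) and \(u\)
span the graph of an element of \(O\). A \emph{plane} is a two-dimensional linear
subspace.

\begin{proposition}\label{prop:boundary}
The following conditions cannot all hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set \(X\) has positive measure in two residue directions, and all
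pairs with distinct residue directions are good.
\item For almost every good pair, the plane spanned by \(x\) and \(u\) contains
a third element of \(U\), and each such element is \(au+bx\) with \(a,b\in k\).
\item Either \textup{(a)} no plane contains a subset of \(X\) of positive
measure, or \textup{(b)} the function \(\theta\) takes countably many values on
\(X\).
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a module.}
Some pair \((a,b)\) serves a dense set of good pairs. By
Theorem~\ref{thm:freiman}, a dense set \(X_0\subset X\) lies in a translate of a
progression \(P\). We may assume that \(X_0\) is uniformly bounded, has one
residue direction, and in case (b) has constant \(\theta\). Put
\[
 G_j=\Bigl\{\sum_ix_ig_i:\ j!\,x_i\in{}^*\ZZ,\ |x_i|\le jN_i\Bigr\},
 \qquad G=\bigcup_{j\text{ standard}}G_j .
\]
Then \(G\) is a \(\QQ\)-vector space, and its elements have unique coordinates.

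Every dense subset of \(G\) spans \(G\) over \(\QQ\). Indeed, it has positive
density on some line parallel to \(g_i\), and a bounded iterated difference set
of a subset of \([-N_i,N_i]\) of positive density contains all multiples, up to
\(N_i\), of some standard integer. It follows that the \(g_i\) are bounded, and
that \(\theta(G)=0\) in case (b). It also follows, for \(\lambda\in k^\times\),
that \(\lambda G=G\) as soon as cosets of \(G\) and \(\lambda G\) share a dense
set. Thus \(E=\{\lambda\in k:\lambda G\subset G\}\) is a field.

Suppose that \(w=au+bx\in U\) for a dense set of pairs with \(x\) in one coset of
\(G\). By Theorem~\ref{thm:freiman}(a), a dense set of these \(u\) lies in a
coset of \((b/a)G\), and a dense set of these \(w\) lies in a coset of \(bG\).
Use this first with \(x\in X_0\), and then with \(x\) in a second residue
direction. By (i) and exhaustion, almost all of \(U\) lies in countably many
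cosets of groups \(\lambda G\). After rescaling each vector by an element of
\(k^\times\), we may assume that these are cosets of \(G\). The same observation
then shows that \(a,b\in E\) for almost every good pair.

\emph{Step 2: adelic coordinates.}
For \(\lambda\in E\), let \(M_\lambda\) be the matrix formed by the coordinates
of the \(\lambda g_i\). Since \(\lambda P\) lies in some \(G_j\), uniqueness of
coordinates and induction on \(\sum|x_i|\) show that \(\lambda\) acts on \(G\)
by \(M_\lambda\). The entries of \(M_\lambda\) have standard denominators, and
they become bounded in the coordinates \(x_i/N_i\). So its characteristic
polynomial lies in \(\QQ[t]\). It vanishes at \(\lambda\), and it is a power of
the minimal polynomial of \(\lambda\). Hence \(E\) is a number field. Put
\(\rho=r/[E:\QQ]\).

Taking the standard parts of the \(x_i/N_i\), and the residues of the \(x_i\)
modulo standard integers, gives an \(E\)-linear map
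\(G\to\Ad_\QQ^r\cong\Ad_E^\rho\) to a module over the adeles. It carries the
counting measure on \(G_j\) to Haar measure on a compact set. Write the
\(E\)-span of our countably many cosets as \(G\oplus C\), and extend the map by
\(C\to C\otimes_E\Ad_E\). We call a set \emph{compact} if finitely many
translates of some \(G_j\) cover it.

The vectors of \(G\) span a space of dimension at most \(\rho\) over
\({}^*\QQ_p\). In case (a), therefore, almost every \(x\in X\) satisfies
\begin{equation}\label{eq:rank}
 \rho\ge3,\qquad\text{or}\qquad \rho\ge2\ \text{ and }\ x\notin G .
\end{equation}
In case (b), the two vectors of a good pair are independent modulo \(G\).

\emph{Step 3: we may assume that \(U\) is compact.}
By (i), the good partners of each \(u\) have measure at least some \(c>0\).
Choose a compact set \(B\subset U\) that misses measure less than \(c/4\). For
fixed \(u\), a plane through \(u\) and exactly one other element \(x\) of \(B\)
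uses up an element of \(U\setminus B\), by (ii). So for almost every \(u\),
\begin{equation}\label{eq:popular}
 \{x\in X\cap B:\ (x,u)\text{ is good},\ au+bx\in B
 \text{ for some }a,b\in E^\times\}
\end{equation}
has measure at least \(c/2\). We claim that the values of \(b\) outside a finite
set \(\Phi\), independent of \(u\), account for measure less than \(c/2\).

In case (a), let \(\mathfrak a\) be the denominator ideal of \(b\). Then \(x\) is
congruent to a multiple of \(u\) modulo \(\mathfrak a\), up to a fixed ideal.
By~\eqref{eq:rank} this condition has codimension at least two. Its measure is
\(O(N(\mathfrak a)^{-2})\), uniformly in \(u\), and this is summable over
\(\mathfrak a\). Likewise, if \(b\) is large at an infinite place, then \(x\) is
close there to the line spanned by \(u\), which has uniformly small measure.
Only finitely many \(b\) remain.

In case (b), the cosets of \(x\) and of \(au+bx\) determine \((a,b)\), so the
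number of relevant pairs \((a,b)\) is bounded in terms of \(B\). Each accounts
for a translate of a subset of \(G_j\cap b^{-1}G_j\), with \(j\) fixed. The
measure of this set tends to zero as the height of \(b\) grows. This proves the
claim.

By~\eqref{eq:popular}, almost every \(u\) has a multiple \(au\) in the compact
set \(B'=B-\Phi B\). We replace \(u\) by this multiple. Changing \(X\) and \(U\)
on null sets, we take them to be internal subsets of \(B'\). Condition (ii)
survives, since each map \((x,u)\mapsto(x,au+bx)\) preserves null sets.

\emph{Step 4: the ordering argument.}
Let \(N=o(N_1)\) be divisible by every standard integer. Let
\(\Lambda\subset{}^*\QQ^r\) be the internal \(\cO_E\)-module generated by the
coordinate vector of \(Ng_1\). Put \(S=\Lambda\cap P\) and \(L=|S|\); this
number is unbounded. Elements of \(G\cap\QQ\Lambda\) are infinitesimal vectors of
\({}^*\QQ_p^D\). Their adelic images vanish at the finite places, and lie on a
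fixed line at each infinite place. Let \(H\) be the product of these lines.

For almost every good pair, the set \(\Psi\) of those \((a,b)\in E^2\) for which
the image of \(au+bx\) lies in the image of \(B'\) modulo \(H\) is finite. In
case (b), cosets determine \((a,b)\). In case (a), it follows
from~\eqref{eq:rank} that almost surely \(x\) and \(u\) are independent at every
place, even modulo \(H\). They are dependent modulo a prime \(\mathfrak q\) with
probability \(O(N(\mathfrak q)^{-2})\), so this happens only finitely often.
Hence \(\Psi\) lies in a compact subset of \(\Ad_E^2\).

We choose a good pair with \(\Psi\) finite and with two further properties.
\begin{itemize}[leftmargin=2em]
\item The sets \(S_0=\{s\in S:x+s\in X\}\) and \(\{s\in S:u+s\in U\}\) have
size \(\gtrsim L\).
\item For all \(a\in E^\times\), \(\beta\in E\) and standard \(j\), only
\(o(L^2)\) pairs \((s,h)\in S\times(G_j\cap\frac1{j!}\Lambda)\) give a good pair
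\((x+s,\,a(u+\beta x+h))\) for which (ii), with coefficients in \(E\), fails.
\end{itemize}
Both hold almost everywhere, by averaging. For the second, note that the new
pair depends injectively on \((x,u)\).

Let \(\beta\) range over the finitely many ratios \(b/a\) with
\((a,b)\in\Psi\) and \(a\ne0\). Let \(M\) be their number and \(e\) a common
denominator. Put
\[
 A_\beta=\{h\in G\cap e^{-1}\Lambda:\ a(u+\beta x+h)\in U
 \text{ for some }(a,a\beta)\in\Psi\}.
\]
These sets lie in some \(G_j\), and \(|A_0|\gtrsim L\). For \(s\in S_0\) and
\(h\in A_\beta\), the pair \((x+s,\,a(u+\beta x+h))\) is good, because \(s\) and
\(h\) are infinitesimal. A third point in its plane has the form
\[
 a'\bigl(u+\beta'x+h+(\beta'-\beta)s\bigr),\qquad \beta'\ne\beta,
 \quad (a',a'\beta')\in\Psi .
\]
So, with \(o(L^2)\) exceptions, \(h-\beta s\) lies in a second set
\(A_{\beta'}-\beta's\).

Order \({}^*\QQ^r\) lexicographically. For small standard \(\varepsilon\), let
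\(T_\beta\) consist of the \(\varepsilon L\) largest elements of \(A_\beta\), or
of all of them if there are fewer. For each \(s\in S_0\), consider the
\(\varepsilon L\) largest elements of \(\bigcup_\beta(A_\beta-\beta s)\). All
their representations come from the sets \(T_\beta\), and an equality
\(h-\beta s=h'-\beta's\) with \(\beta\ne\beta'\) determines \(s\). Therefore
\[
 \varepsilon L\,|S_0|\le M^2\varepsilon^2L^2+o(L^2),
\]
which is false for small \(\varepsilon\).
\end{proof}

\section{From finite to stationary arrangements}\label{sec:limit}

In the next statement the lines may carry labels in a Polish space. The weight
of a line is \(W(\text{label})\), where \(W\ge1\) is a function with compact
sublevel sets.

\begin{proposition}\label{prop:limit}
Consider a sequence of sets of \(n\to\infty\) lines meeting \(\ZZ_p^2\), of total
weight \(\lesssim n\). Suppose that \(\gtrsim n^2\) points of \(\ZZ_p^2\) lie on
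three pairwise separated lines, and let \(\mathcal N\) be a set of \(o(n^2)\)
points. After suitable random translations and dilations, a subsequence converges
in law to a stationary arrangement, possibly with repeated lines, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item all labels in the limit have finite weight, and with positive probability
the limit contains two separated lines;
\item the probability that a fixed ball contains a point of \(\mathcal N\) tends
to zero;
\item the upper limit of the probability that two lines cross in a fixed ball at
an angle at most \(\varepsilon\) tends to zero with \(\varepsilon\).
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a set \(F\) of \(\gtrsim n^2\) of the given points, each with a separated
triple \((u,v,w)\), such that the three directions are fixed modulo \(p^2\).
Multiply these directions by units so that their sum is zero modulo \(p^2\). Let
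\(x\in F\) be uniformly random. Let \(\beta_j\) be the ball of radius \(p^{-j}\)
about \(x\), and put \(t(\beta)=|F\cap\beta|\).

\emph{Entropy at one scale.}
Identify each ball with \(\ZZ_p^2\), and let \(z\) be the position of \(x\) in
\(\beta_j\). Pairing \(z\) with the three directions gives three random variables
modulo \(p\), with sum zero. Given \(\beta_j\), they are functions of \(u\),
\(v\) and \(w\) respectively, and any two of them determine \(\beta_{j+1}\). Let
\(\Delta(\beta_j)\) be the sum of their three pairwise mutual informations. Define
\(\Delta'(\beta_j)\) in the same way modulo \(p^2\). By the chain rule, the
expected term belonging to \((u,v)\) in \(\Delta(\beta_j)\) is at most
\(I(u;v\mid\beta_j)-I(u;v\mid\beta_{j+1})\). Since
\(I(u;v)\le2\log n-\log|F|\lesssim1\), we obtain
\begin{equation}\label{eq:defect}
 \mathbb E\sum_j\bigl(\Delta(\beta_j)+\Delta'(\beta_j)\bigr)\lesssim1 .
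\end{equation}

Pairwise independent variables with sum zero in a finite abelian group are
uniform on cosets of one subgroup. So \(\Delta=0\) only if \(z\bmod p\) is
constant or uniform. Call a ball \emph{full} if the law of \(z\bmod p\) is within
a small fixed distance of the uniform law, and let \(h\) be the entropy of this
law. Then
\begin{equation}\label{eq:gap}
 2\log p-h\lesssim\Delta\ \text{ on full balls},\qquad
 h\lesssim\Delta\ \text{ on the others}.
\end{equation}
By compactness it suffices to check this near the zeros of \(\Delta\). We have
\(\Delta=2\sum h_i-3h\), where the \(h_i\) are the three marginal entropies.
Near the uniform law, Taylor expansion and orthogonality give
\(\sum(\log p-h_i)\le(1+o(1))(2\log p-h)\). Near a point mass of weight
\(1-\delta\) we have \(h\sim\delta\log(1/\delta)\). There
\(\sum h_i\ge(2-o(1))h\), because every other value changes at least two of the
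variables. This proves~\eqref{eq:gap}.

The only subgroup of \(\ZZ/p^2\) that maps onto \(\ZZ/p\) is the whole group.
Hence, again by compactness, \(\Delta'\gtrsim1\) on every full ball that has a
child which is not full.

\emph{The last long run.}
By~\eqref{eq:defect} and~\eqref{eq:gap}, the following three quantities are
bounded in probability.
\begin{itemize}[leftmargin=2em]
\item The number of maximal runs of full balls in the sequence \((\beta_j)\).
\item The sum of \(\log(t(\beta_j)/t(\beta_{j+1}))\) over the balls that are not
full.
\item The largest partial sum, in absolute value, of
\(\log(p^2t(\beta_{j+1})/t(\beta_j))\) over the full balls.
\end{itemize}
For the third one, the terms have conditional mean and variance \(O(\Delta)\), so
Doob's inequality applies. Since \(t(\beta_j)\) decreases from \(|F|\) to \(1\),
almost surely there is a last run of unbounded length, and \(t\) is bounded at
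its end.

Thus there is a standard \(C\) with the following property. For every standard
\(k\), at least a proportion \(1/C\) of the points \(x\) have an index \(j\) such
that \(\beta_j\) is full and
\[
 p^{2k}/C\le t(\beta_j)\le Cp^{2k},\qquad t(\beta_{j+k})\le C .
\]
These balls \(\beta_j\) have bounded overlap, since a child of a full ball has at
most half of its points. So \(\gtrsim n^2/p^{2k}\) of them have the property that
\(F\) meets \(\gtrsim p^{2k}\) of their sub-balls of relative radius \(p^{-k}\).
Choose one such ball at random. By Lemma~\ref{lem:count} and a count of pairs of
lines, the expected weight of the lines meeting it is \(\lesssim p^k\). It meets
\(\mathcal N\) with probability \(o(1)\). The implied constants do not depend on
\(k\).

Dilate this ball to radius \(p^k\), put the origin at a Haar random point of it,
and let \(k\to\infty\) slowly. The resulting laws are tight, and every limit is
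stationary and satisfies (i) and (ii).

For (iii), suppose that two lines cross at an angle at most \(\varepsilon\) in a
ball of radius \(\rho\) met by at most \(T\) lines. Inside the surrounding ball
of radius \(\rho/\varepsilon\), they meet the same balls of radius \(\rho\). So
each of the lines meeting the larger ball has at most \(T\) such partners. The
larger ball consists of \(\varepsilon^{-2}\) smaller ones and meets
\(O(\rho/\varepsilon)\) lines on average. The probability in (iii) is therefore
\(O(T\rho\varepsilon+\rho/T)\).
\end{proof}

\section{Stationary arrangements}\label{sec:stationary}

In this section we prove Theorem~\ref{thm:stationary}. Suppose that \(\Omega\) is
a counterexample. Passing to an ergodic component, we may assume that it is
ergodic and that its lines are not all parallel.

\subsection{Marks}

A \emph{mark} is a stationary labelling \(\varphi(u)\in\QQ_p\), possibly using
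extra randomness, that satisfies every linear relation holding between the
equations of three concurrent lines. The two coordinates of \(\theta_u\) are
marks. Given \(d\) jointly stationary marks beginning with these, write
\[
 \hat u=(\theta_u,\varphi_3(u),\dots,\varphi_d(u))\in\QQ_p^d,
 \qquad \check u=(\hat u,q_u)\in\QQ_p^{d+1}.
\]
Concurrent lines give collinear points \([\check u]\in\PP^d\). In suitable
coordinates, every line of \(\Omega_R\) is separated from a fixed proportion of
the others. Theorem~\ref{thm:dsw} therefore bounds the number of linearly
independent marks. We fix an ergodic labelling by linearly independent marks with
\(d\) maximal.

Let \(\mu\) be the distribution of \([\hat u]\in\PP^{d-1}\). Going up in
dimension, list the proper irreducible subvarieties \(Z_i\) that have positive
mass outside the listed ones of smaller dimension. There are countably many. The
restriction \(\mu_0\) of \(\mu\) to the complement of \(\bigcup Z_i\) vanishes on
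all proper subvarieties. We call a line \emph{generic} if
\([\hat u]\notin\bigcup Z_i\).

\begin{lemma}\label{lem:generic}
One has \(\mu_0\ne0\).
\end{lemma}

\begin{proof}
Suppose that \(\mu_0=0\). We claim that, with positive probability, the
projective line joining two marks with different directions lies in no \(Z_i\).
Otherwise, take \(Z\) of maximal dimension among the \(Z_i\). Its join with a
\(Z_i\) lies in a listed variety, and so equals \(Z\), unless the direction is
constant on \(Z\cup Z_i\). As there are two directions, the direction is not
constant on \(Z\). Hence \(Z\) is linear and contains all marks, contrary to their
independence.

Write \(\hat u=(\theta_u,\varphi(u))\). The lines through an intersection point
satisfy \(\varphi=M\theta\) for one matrix \(M\). By the claim, after a change of
coordinates there is a set \(F\) of intersection points, of positive intensity,
with two properties. Each point of \(F\) lies on lines with three fixed distinct
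residue directions. Its matrix \(M\) lies in a fixed compact set of matrices whose
graphs are contained in no \(Z_i\). Choose also an integrable weight
\(W(\hat u)\ge1\) whose sublevel sets are compact and lie over finite unions of
the \(Z_i\).

For each \(j\), divide the space of matrices into balls of radius \(p^{-j}\). To
the ball with centre \(M_0\), attach the lines for which
\[
 \psi(u)=p^{-j}\bigl(\varphi(u)-M_0\theta_u\bigr)
\]
is integral. Let \(\lambda\) be their weighted intensity, and let \(t\) be the
intensity of the points of \(F\) with \(M\) in this ball. A separated pair is
attached to only one ball. As in Lemma~\ref{lem:count}, it follows that
\(\sum\lambda\sqrt t\lesssim1\lesssim\sum t\). So some ball has
\(0<\lambda\lesssim\sqrt t\). Take its lines in a large \(B_R\), labelled by
\((\hat u,\psi)\), and apply Proposition~\ref{prop:limit} as \(j\to\infty\). We
may assume that \(M_0\) converges.

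In the limit, every \([\hat u]\) lies on the limiting graph and in some \(Z_i\).
So there are only countably many directions. Consider two crossing lines for
which \(\psi\) is an integral linear function of \(\theta\). By
Proposition~\ref{prop:limit}(iii), their common point lies on a line with a third
direction, and the three vectors \((\theta,\psi,q)\) are dependent. The
coefficients lie in the countable field generated by the directions.

Take a typical realization of an ergodic component with two separated lines. For
unbounded \(i\), let \(X=U\) be the set of vectors \((\theta,\psi,p^iq)\) of the
lines that meet \(B_{p^i}\) and have a standard direction. Let \(O\) be the set of
integral maps. This contradicts Proposition~\ref{prop:boundary}, case (b).
\end{proof}

From now on we use coordinates in which \(\mu_0\) charges two residue directions.

\subsection{Rigidity}

A \emph{deformation} of \(\Omega_R\) assigns to each of its lines \(u\) an affine
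function \(\xi_u\) on \(u\). We require that
\[
 a\xi_u(x)+b\xi_v(x)+c\xi_w(x)=0
\]
whenever \(u,v,w\) pass through \(x\in B_R\) and
\(a\check u+b\check v+c\check w=0\). The deformation is \emph{linear} if
\(\xi_u(x)=\langle T\check u,(x,1)\rangle\) for a linear map
\(T\colon\QQ_p^{d+1}\to\QQ_p^3\).

\begin{proposition}\label{prop:rigid}
With probability tending to \(1\) as \(R\to\infty\), every deformation of
\(\Omega_R\) is linear.
\end{proposition}

\begin{proof}
\emph{Step 1: normalization.}
There are \(c,\delta>0\) such that, with probability tending to \(1\), every line
of \(\Omega_R\) is separated from at least \(5cR\) others, and every sub-ball of
radius \(\delta R\) meets fewer than \(cR\) lines. We work on this event. Let
\(|\xi_u|\) be the maximum of \(|\xi_u(x)|\) on \(u\cap B_R\). Let \(\|\xi\|\) be
the least number that bounds \(|\xi_u|\) outside a set of at most \(cR\) lines,
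which we call exceptional.

Fix \(u\). Of the lines \(v\) separated from \(u\), at most \(cR\) are
exceptional. For at most \(cR\) others, all further lines through \(u\cap v\) are
exceptional. So for at least \(3cR\) lines \(v\), the point \(u\cap v\) lies on
two non-exceptional lines \(v,w\ne u\). At this point \(\xi_u\) is bounded by
\(\|\xi\|\) divided by the angle of \(v\) and \(w\). Hence \(\|\xi\|=0\) forces
\(\xi=0\). Moreover \(|\xi_u|\le\|\xi\|/(\delta\eta)\), unless \(2cR\) of these
angles are smaller than \(\eta\). The expected proportion of lines \(u\) with so
many small angles tends to zero with \(\eta\), uniformly in \(R\).

If a non-linear deformation exists, choose one with
\begin{equation}\label{eq:normalized}
 1=\|\xi\|\le\|\xi-\xi'\|\qquad\text{for all linear }\xi'.
\end{equation}
Otherwise put \(\xi=0\). We make this choice measurably, after a Haar random
translation, so that the joint law is invariant under \(B_R\). By the previous
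paragraph, the numbers \(|\xi_u|\), for the lines meeting a fixed ball, are tight
as \(R\to\infty\).

\emph{Step 2: the local form.}
Label each line by the value of \(\xi_u\) at a point nearest to the origin. The
law of the marked arrangement does not depend on \(R\), so along a subsequence
these labels converge in law with the marked arrangement held fixed. On a fixed
ball, \(\xi_u\) varies by \(O(|\xi_u|/R)\). The limit is therefore a mark. By the
maximality of \(d\), on each ergodic component it is a linear function of
\(\hat u\).

Define \(\alpha_R(0)\in\QQ_p^d\) by interpolating the labels on \(d\) nearby lines
with independent marks, and define \(\alpha_R(x)\) by translation. These vectors
are tight, and they change by \(o(1)\) in probability under bounded translations.
Furthermore,
\begin{equation}\label{eq:local}
 \xi_u(x)=\langle\alpha_R(x),\hat u\rangle+o(1)
\end{equation}
for all but a proportion \(o(1)\) of the pairs \(x\in u\), and likewise at
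crossing points.

\emph{Step 3: continuity.}
Let \(r\to\infty\) with \(r=o(R)\). Let \(\hat u_0\) lie in the support of the
generic marks, and let \(\eta>0\). There are two sets of marks of positive
measure, within \(\eta\) of \(\hat u_0\), whose directions lie in disjoint discs.
Tile \(B_R\) by cosets of a lattice containing \(B_r\), of diameter \(O(r)\), with
respect to which these two sets are separated.

In a random tile, choose independently a line \(u\) from the first set with a
point \(x\in u\), and a line \(v\) from the second set with a point \(y\in v\).
Then \(z=u\cap v\) lies in the tile, on which \(\xi_u\) and \(\xi_v\) are
asymptotically constant. By~\eqref{eq:local},
\[
 |\langle\alpha_R(x)-\alpha_R(y),\hat u_0\rangle|
 \le\eta\max\bigl(|\alpha_R(x)|,|\alpha_R(y)|,|\alpha_R(z)|\bigr)+o(1).
\]
By the ergodic theorem, each of \(x,y,z\) becomes nearly uniform in the tile after
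a large bounded random translation, which changes \(\alpha_R\) by \(o(1)\). So the
maximum on the right is tight, uniformly in \(\eta\). Let \(\eta\to0\), and use
\(d\) independent vectors \(\hat u_0\). We find that \(\alpha_R\) is asymptotically
constant on the cosets of \(B_r\), for every \(r=o(R)\).

Rescale \(B_R\) to \(\ZZ_p^2\). The functions \(\alpha_R\) are now tight for
convergence in measure. Let \(\alpha\colon\ZZ_p^2\to\QQ_p^d\) be a limit in law.
By~\eqref{eq:local} and equidistribution, for almost every mark \(\hat u\) the
function \(\langle\alpha,\hat u\rangle\) is affine on almost every line of
direction \(\theta_u\).

\emph{Step 4: the functional equation.}
Take a generic mark \(\hat u\), and write it as a combination of \(d\) generic
marks from another residue direction. In coordinates with \(t=\theta_u\cdot x\)
we have \(\langle\alpha,\hat u\rangle=g(t)+s\,h(t)\). This function is killed by
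the product of second differences along the \(d\) other directions, and their
steps change \(t\) by arbitrary elements of \(\ZZ_p\). Looking first at the
coefficient of \(s\), we see that all differences of some fixed order kill \(h\),
and then \(g\). A measurable function \(\ZZ_p\to\QQ_p\) with this property is
almost everywhere a polynomial, because measurable additive maps are continuous.
So \(\alpha\) is a polynomial.

Its second derivative along the lines of direction \(\theta_u\) is orthogonal to
\(\hat u\) for a Zariski dense set of marks, hence for all \(\hat u\). Thus
\(\alpha_3,\dots,\alpha_d\) are affine, and
\[
 \partial_2^2\alpha_1=\partial_1^2\alpha_2=0,\qquad
 \partial_1^2\alpha_1=2\partial_1\partial_2\alpha_2,\qquad
 \partial_2^2\alpha_2=2\partial_1\partial_2\alpha_1 .
\]
It follows that \((\alpha_1,\alpha_2)\) is an affine map plus \(\ell(x)\,x\), with
\(\ell\) linear. Since \(\theta_u\cdot x=-q_u\) on \(u\), the functions
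\(\langle\alpha,\hat u\rangle\) form a linear deformation \(\xi'\).
By~\eqref{eq:local}, \(\|\xi-\xi'\|\to0\) in probability.
So~\eqref{eq:normalized} has probability tending to zero.
\end{proof}

\begin{corollary}\label{cor:algebraic}
Almost surely, all the points \([\check u]\) have algebraic coordinates in a
suitable projective frame.
\end{corollary}

\begin{proof}
Almost surely there are arbitrarily large \(R\) such that every deformation of
\(\Omega_R\) is linear and its points \([\check u]\) lie on no quadric.

Let \(f\) be any function on \(\Omega_R\) satisfying the linear relations at the
points of \(B_R\). It defines a deformation by constant functions, so
\(T\check u=(0,0,f(u))+\lambda_u(\theta_u,q_u)\) for some \(T\) and scalars
\(\lambda_u\). The first two coordinates give a quadratic equation, which must
hold identically. Hence \(\lambda_u\) is constant, and \(f\) is a linear function
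of \(\check u\).

Now let \(\partial\) be a derivation of the field \(\QQ_p\). Differentiating the
relations shows that \(\partial\theta_u\cdot x+\partial q_u\) is a deformation.
Thus
\[
 \partial(\theta_u,q_u)=T\check u+\lambda_u(\theta_u,q_u).
\]
For a three-term relation \(\sum a_u\check u=0\), it follows that
\((\partial a_u+\lambda_ua_u)\) is proportional to \((a_u)\). So the coordinates of
\(\partial\check u-\lambda_u\check u\) satisfy all the relations, and they are
linear in \(\check u\). Therefore \(\partial\) kills every projective invariant of
the points \([\check u]\). An element killed by all derivations is algebraic over
\(\QQ\).
\end{proof}

\subsection{Almost all primes}

To apply Proposition~\ref{prop:boundary}, we must scale the vectors \(\check u\)
so that the coefficients of their relations have bounded height and degree.

Fix a small \(\eta>0\). A \emph{patch} is a ball of a large radius \(\rho\). Its
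\emph{type} is the projective class of the points \([\check u]\) of the lines
meeting it. By Corollary~\ref{cor:algebraic} there are countably many types. Fix a
large finite list of them. A patch is \emph{good} if:
\begin{itemize}[leftmargin=2em]
\item its type is in the list;
\item its number of generic lines is within a factor \(1\pm\eta\) of the mean;
\item no hyperplane contains more than a proportion \(\eta\) of its generic lines.
\end{itemize}
A good patch is \emph{regular} if every ball of radius \(r\ge\rho\) containing it
has two properties. In each residue direction, its number of generic lines is
within a factor \(1\pm\eta\) of the mean. At most \(\eta r^2\) pairs of lines cross
in its bad patches. By equidistribution and the maximal inequality, we can choose
\(\rho\) and the list so that a patch is regular with probability at least
\(1-\eta\).

Write the listed types over a number field \(E\). Choose a finite set \(S\) of
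places, containing the infinite ones, such that \(\cO_S\) is principal and all
non-zero minors of the coordinate matrices are \(S\)-units.

\begin{lemma}\label{lem:units}
For small \(\eta\), there are coordinates on \(\PP^d\) in which every line meeting
a regular patch is represented by a primitive vector of \(\cO_S^{d+1}\). Three
lines concurrent in a regular patch satisfy a relation whose coefficients are
\(S\)-units.
\end{lemma}

\begin{proof}
Call a set \(\cH\) of generic lines \emph{polarized} if its proportion in each good
patch is either \(O(\eta)\) or \(1-O(\eta)\). We claim that the same alternative
then holds in all regular patches.

Let \(f\) be the proportion of \(\cH\) in a ball of radius \(r\) containing a
regular patch. At least two residue directions are well represented, so
\(\gtrsim\min(f,1-f)\,r^2\) separated generic pairs have exactly one member in
\(\cH\). They cross in the ball. Counting patch by patch, there are only
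\(O(\eta r^2)\) such pairs. Hence \(\min(f,1-f)=O(\eta)\). A ball has about \(1/p\)
of the generic lines of its parent, so the alternative cannot change along the
chain of balls containing a regular patch. Any two such chains merge, which proves
the claim.

Use the coordinates of one regular patch. The set of \(E\)-rational generic lines
is polarized: if its proportion in a good patch exceeds \(C_d\eta\), then it
contains a projective frame there, and hence the whole patch. So all regular
patches define the same \(E\)-structure.

At a place \(v\notin S\), each good patch defines a lattice up to scaling, over a
valuation ring of \(\overline\QQ\) above \(v\). In its reduction, a hyperplane
contains at most a proportion \(\eta\) of the generic lines of the patch. Let
\(\Lambda\) be the lattice of our regular patch and \(\Lambda'\) that of any good
patch. Scale \(\Lambda'\subset\Lambda\) so that the reduced map \(\pi\) is non-zero.
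For a hyperplane \(H\) in the reduction of \(\Lambda\), let \(\cH\) be the set of
generic lines reducing into \(H\). Its proportion in the good patch is at least
\(1-\eta\) if \(H\) contains the image of \(\pi\), and at most \(\eta\) otherwise.
So \(\cH\) is polarized, and by the claim \(\pi\) is onto for every regular patch.

All regular patches thus define the same lattice class at every \(v\notin S\).
Since \(\cO_S\) is principal, their coordinate changes lie in
\(\mathrm{GL}_{d+1}(\cO_S)\) up to scalars. The lemma follows from the choice of
\(S\).
\end{proof}

\subsection{The remaining places}

Fix a typical realization and take the ultraproduct of the sets \(\Omega_R\) along
a sparse sequence of radii, with size parameter \(R\). We identify lines with their
points \([\check u]\in\PP^d({}^*\overline\QQ)\).

\begin{lemma}\label{lem:norm}
For each absolute value of \(\overline\QQ\), there is an internal norm for which
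every hyperplane is infinitesimally close to only a null set of generic lines.
\end{lemma}

\begin{proof}
Hyperplanes contain \(o(R)\) generic lines, so all but \(o(R)\) generic lines can be
divided into bases. The mean of \(\log\|\check u\|\) over these bases is bounded
below on the norms of a fixed volume. Following Forster~\cite{Forster}, we choose a
norm that minimizes it up to \(o(1)\). No hyperplane \(H\) is infinitesimally close
to almost all generic lines. Otherwise we could lower the mean by shrinking \(H\)
and expanding a complementary line.

Consider a listed type, with its fixed coordinates, and a linear form \(h\). The
vectors on which \(|h|\) is less than a small standard multiple of its maximum
contain no basis. So \(|h|\) is constant up to a bounded factor on all but a
proportion \(\eta\) of the generic lines of a good patch. The same holds for the
norm, and hence for the distance to \(H\), with \(O(\eta)\) in place of \(\eta\).
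Letting \(\eta\to0\), we see that for almost every separated generic pair the two
distances to \(H\) have bounded ratio. If a set of positive measure were
infinitesimally close to \(H\), then almost all generic lines would be.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stationary}]
Take a sequence \(\eta\to0\). Extend all places in the corresponding sets \(S\) to
\(\overline\QQ\), and choose the norms of Lemma~\ref{lem:norm}. Let \(U\) be the set
of lines which, at none of these countably many places, are infinitesimally close
to a set of lines of positive measure. Let \(X\) be the set of generic lines in
\(U\). It contains almost all generic lines.

For almost every pair \((x,u)\in X\times U\) crossing in \(B_R\), each third line
\(w\) through the crossing point lies in \(U\). Indeed, at each place only countably
many infinitesimal clusters have positive measure. If \(w\) lies in one of them,
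then \(x\) is infinitesimally close to the projective line joining \(u\) to that
cluster, which has probability zero. Almost every crossing has bounded
multiplicity, so the pairs \((x,w)\) and \((u,w)\) also avoid null sets. Hence no
two of \(x,u,w\) are infinitesimally close at any of our places.

Fix \(\eta\) and use the primitive vectors of Lemma~\ref{lem:units}. By Dirichlet's
unit theorem, we can scale each of them by an \(S\)-unit so that its norms at the
places of \(S\) are all comparable to one number. For a triple as above in a regular
patch, the three terms of the relation have comparable norms at each place of \(S\).
By the product formula, the three numbers are comparable. So the ratios of the
coefficients are \(S\)-units that are bounded at every place. They are therefore
standard algebraic numbers.

It remains to find one scaling that works for all \(\eta\). Choose a random base
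line in \(X\). Join each \(u\in U\) to it by a random path of two or three separated
pairs, with inner vertices in \(X\). Choose a third line at each crossing, and scale
along the path so that the two lines of each step have equal coefficients in their
relation. This defines a multiple \(\lambda_u\check u\), and for almost every \(u\)
the scalar \(\lambda_u\in{}^*\QQ_p\) has bounded valuation.

In this scaling, each ratio of coefficients in a triple \((x,u,w)\) equals a product
of such ratios around a closed walk of bounded length. That product does not depend
on the scaling. With probability tending to \(1\) as \(\eta\to0\), all crossings of
the walk lie in regular patches. So for almost every pair the ratios lie in
\(k=\overline\QQ\cap\QQ_p\).

Write \(R=p^i\) and consider the vectors \(\lambda_u(\hat u,p^iq_u)\). Let \(O\)
consist of the maps whose last component is integral. Then the conditions of
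Proposition~\ref{prop:boundary} hold, in case (a). This contradiction proves the
theorem.
\end{proof}

\begin{corollary}\label{cor:ball}
There is no sequence of sets of \(n\to\infty\) lines such that \(\ZZ_p^2\) contains
\(\gtrsim n^2\) points lying on three pairwise separated lines, but only \(o(n^2)\)
double points.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:limit}, with \(\mathcal N\) the set of double points. By
(ii) and (iii), every intersection point of the limit lies on three distinct lines.
Together with (i), this contradicts Theorem~\ref{thm:stationary}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

If \(m\ge2n/3\), then each of the \(n-m\) lines missing a point of multiplicity
\(m\) carries at least \(2m-n\ge n/3\) double points on the lines through that
point. So if Theorem~\ref{thm:main} fails, there is a sequence of arrangements over
\(K\) with
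\[
 n\to\infty,\qquad m\le 2n/3,\qquad t_2=o(n^2).
\]
By Beck's theorem, which holds over \(\CC\) by~\cite{Toth}, the condition
\(m\le2n/3\) forces \(\gtrsim n^2\) singular points. Hence there is a \emph{dense
family}, by which we mean a set of \(\gtrsim n^2\) concurrent triples \((u,v,w)\)
with distinct common points. Passing to a dense subfamily, we may always assume that
\(u,v,w\) range over disjoint sets.

Every finitely generated field of characteristic zero embeds in \(\QQ_p\) for
infinitely many \(p\)~\cite{Cassels}. We fix such an embedding with \(p\ge5\), and a
line at infinity that misses all singular points.

\subsection{Valuations}

\begin{lemma}\label{lem:additive}
Every dense family has a dense subfamily on which
\[
 f(u)+g(v)=h(w)
\]
for injective integer-valued functions \(f,g,h\), after a permutation of the three
classes. Here \(h(w)\) is the valuation of the slope \(s_w\) of \(w\), in suitable
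coordinates.
\end{lemma}

\begin{proof}
The directions of a triple lie in three different branches at a vertex of the
Bruhat--Tits tree. Call a branch \emph{light} if it contains fewer than
\(\varepsilon n\) directions of the arrangement. If \(u\) and \(v\) lie in two light
branches at one vertex, then \(v\) lies in a light branch at the root of the largest
light branch containing \(u\). So there are \(O(\varepsilon n^2)\) such pairs, and
for small \(\varepsilon\) most triples have two branches that are not light. By
averaging, there are two fixed directions that lie in the branches of \(u\) and of
\(v\), say, for a dense subfamily. Take them as the axes of coordinates \((y,z)\).
Then
\[
 |s_u|<|s_w|<|s_v|
\]
for every triple. We may assume that every \(w\) lies in \(\gtrsim n\) triples.

There are \(\gtrsim n^3\) pairs of triples \((u,v,w)\), \((u',v',w)\) with a common
line \(w\). Let \((y,z)\) and \((y',z')\) be their points, and consider the smallest
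product of two discs containing both. For all but \(O(\varepsilon n^3)\) pairs, this
box contains at least \(\varepsilon n\) points of the family on \(w\). The first and
second lines of their triples cross each other inside the box, which gives
\(\varepsilon^2n^2\) pairs of lines. So one point lies in \(\gtrsim n^3\) of the
boxes. Take it as the origin. For these boxes,
\[
 \max(|z|,|z'|)=|z-z'|=|s_w|\,|y-y'|=|s_w|\max(|y|,|y'|).
\]
Write \(u\) as \(z=s_uy+b_u\), and \(v\) as \(y=z/s_v+c_v\). If \(|z|\) attains the
first maximum, then \(|z|=|b_u|\). If \(|y|\) attains the second, then
\(|y|=|c_v|\).

Suppose that the two maxima are attained at different triples for \(\gtrsim n^3\)
pairs. Then \(|s_w|=|b_u/c_{v'}|\). Fixing \(u\) and \(v'\), we see that \(|s_w|\) is
constant on a dense subfamily. After rescaling \(z\), its triples are separated, and
a ball containing all of them contradicts Corollary~\ref{cor:ball}. Hence on a dense
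subfamily
\begin{equation}\label{eq:valuations}
 |z|=|b_u|,\qquad |y|=|c_v|,\qquad |s_w|=|z/y| .
\end{equation}

Divide \((\QQ_p^\times)^2\) into cosets of \((1+p\ZZ_p)^2\). Each coset is an affine
image of \(\ZZ_p^2\) in which our triples are separated. Suppose that a coset
contains \(t\) points of the family and meets \(N\) lines of the arrangement. By
Lemma~\ref{lem:count},
\[
 \sum N\sqrt t\lesssim n^2\lesssim\sum t .
\]
So most of the family lies in cosets with \(N\lesssim\sqrt t\) and with \(o(t)\)
double points. By Corollary~\ref{cor:ball}, these cosets have bounded \(t\).

Let \(f(u)\), \(g(v)\) and \(h(w)\) be the valuations of \(b_u\), \(1/c_v\) and
\(s_w\). By~\eqref{eq:valuations}, \(f+g=h\), and any two of these values determine
the triple up to boundedly many choices. So each value of each function occurs in
\(\lesssim n\) triples. After discarding the lines that lie in few triples, all
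fibres are bounded. A random choice of one line from each fibre retains a dense
subfamily.
\end{proof}

\subsection{The cubic}

From now on we work with the dual set \(\mathcal P\) of \(n\) points.

\begin{lemma}\label{lem:cubic}
Every dense family has a dense subfamily lying on a cubic which is irreducible, or a
conic together with a line, or a triangle.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:additive} and Theorem~\ref{thm:freiman}, we may assume that the
pairs \((f(u),g(v))\) form a dense subset of a translate of \(P\times P\). A subset
of positive density in a large square of \(\ZZ^2\) contains a homothetic copy of any
given finite square~\cite{FK}. Apply this in bounded squares in the direction
\(g_1\). For every standard \(L\) we obtain one step \(e\ne0\) and \(\gtrsim n^2\)
\emph{grids}
\[
 (u_a,v_b,w_{a+b}),\qquad 0\le a,b\le L,
\]
of triples of the family, along whose three \emph{strings} \((u_a)\), \((v_b)\),
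\((w_c)\) the functions \(f,g,h\) advance by \(e\). Each string is determined by its
first point.

The nine points \(u_{a+i},v_{b+i},w_{a+b+i}\) with \(|i|\le1\) form the intersection
of two triples of lines. By Chasles' theorem, a cubic through eight of them contains
the ninth. By induction, a cubic through \(u_0,\dots,u_3,v_0,v_1,v_2,w_1,w_2\)
contains the whole grid, except perhaps \(w_0\) and \(w_{2L}\). Passing to sub-grids
by~\cite{FK} again, we may assume that each string is long and lies on one
irreducible component. Since the lines of the triples are distinct, these components
form a reduced cubic, and a component of degree \(j\) carries \(j\) strings.

The cubic does not consist of three concurrent lines. In that case the \(w_c\) would
form an arithmetic progression in a coordinate on their line, and \(s_{w_c}\) would
be a fractional linear function of \(c\). Its valuation would be constant outside two
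residue classes modulo \(p\), although \(e\ne0\).

A string on an irreducible cubic determines that cubic. A string on a conic or on a
line is an orbit of a projectivity of that curve, and it determines this
projectivity. The fixed points are the points where the other components meet the
curve. So a string on a conic determines the whole cubic, and each vertex of a
triangle is determined, up to two choices, by either of two strings. On a dense
graph, a function of the edges that is determined by either endpoint is constant on
a dense subgraph. Hence one cubic serves a dense set of grids.
\end{proof}

\subsection{Torsion}

Let \(\Gamma\) be a cubic given by Lemma~\ref{lem:cubic}. Its components contain many
\(K\)-points, so they are defined over \(K\). We claim that there are dense sets
\(X,U\subset\mathcal P\) of smooth points of \(\Gamma\), with \(X\) on one component,
such that
\begin{equation}\label{eq:closed}
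 \text{for almost all }(x,u)\in X\times U,\text{ the third point of }\Gamma
 \text{ on }xu\text{ lies in }U.
\end{equation}

If \(\Gamma\) is irreducible, let \(X=U\) consist of the points of \(\mathcal P\) on
it. If it is a conic and a line, take \(X\) on the line and \(U\) on the conic in the
same way. Suppose that~\eqref{eq:closed} fails. Since \(t_2=o(n^2)\), we obtain a
dense family of triples \((x,u,w)\) with \(w\notin\Gamma\). By
Lemma~\ref{lem:cubic}, a dense subfamily lies on a cubic. By B\'ezout's theorem that
cubic is \(\Gamma\), a contradiction.

Suppose that \(\Gamma\) is a triangle. Call a dense subset of a side
\emph{multiplicative} if it lies in a multiplicative group of bounded rank, in a
coordinate whose zero and pole are the two vertices. Apply
Theorem~\ref{thm:freiman} in \(K^\times\) modulo its finite torsion subgroup. It shows
that every dense family on a triangle has a dense subfamily whose three classes are
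multiplicative.

A dense set cannot be multiplicative for two different pairs of vertices. Indeed, the
two coordinates would satisfy an irreducible relation \(att'+bt+ct'+d=0\) with at
least three terms. Such an equation has boundedly many solutions without a vanishing
subsum in a group of bounded rank~\cite{ESS}, and boundedly many solutions with one.

Let \(X\) be a multiplicative subset of one side. Let \(U\) be the essential union of
the multiplicative subsets of \(\mathcal P\) on the other two sides.
If~\eqref{eq:closed} fails, then Lemma~\ref{lem:cubic} gives a dense family of
triples \((x,u,w)\) with \(w\notin U\), lying on a triangle that shares two sides
with \(\Gamma\). By the previous paragraph it has the same vertices, so it is
\(\Gamma\). A dense set of these \(w\) is then multiplicative, a contradiction. This
proves~\eqref{eq:closed}.

Let \(J\) be the group of \(K\)-points of \(\operatorname{Pic}^0(\Gamma)\), which is
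an elliptic curve, a one-dimensional torus or the additive group. The order of its
torsion subgroup is at most a constant \(T_K\). For elliptic curves over number fields
of bounded degree this is Merel's theorem~\cite{Merel}. For finitely generated \(K\)
it follows by specializing, with good reduction, to a number field of bounded degree.
For tori it holds because a quadratic extension of \(K\) contains boundedly many
roots of unity.

Let \(Y\) be a dense part of \(U\) consisting of all its points on one component. The
composition of the third-point maps of \(x,x'\in X\) acts on this component as
translation by \(\pm(x-x')\in J\). By~\eqref{eq:closed}, there is a set
\(A\subset J\) with \(|A|\gtrsim n\) such that \(|Y\mathbin\triangle(Y+a)|=o(n)\) for
all \(a\in A\).

For standard \(j\), each element \(a\) of the \(j\)-fold sumset \(jA\) then satisfies
\(|Y\cap(Y+a)|\ge|Y|/2\). Counting pairs in \(Y\), we get \(|jA|\le2|Y|\le2n\). On the
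other hand, Kneser's theorem~\cite{TaoVu} gives
\[
 |jA|\ge j|A|-(j-1)T_K .
\]
For large \(j\) these two bounds are incompatible. Theorem~\ref{thm:main} is
proved.\qed

\section{Further questions}\label{sec:questions}

First, Merel's bound depends only on the degree of the field. It is natural to expect
the same of \(c_K\) and \(n_K\). This would follow from a version of
Sections~\ref{sec:limit} and~\ref{sec:stationary} over finite extensions of
\(\QQ_p\). There the additive group of the residue field may have non-trivial proper
subgroups, so~\eqref{eq:gap} has to be replaced.

Second, Problem~\ref{prob} is still open over \(\CC\). By Theorem~\ref{thm:main}, no
number field can contain the coordinates of arbitrarily large counterexamples. Our
method needs a place whose residue field stays fixed while the number of lines grows,
and a general sequence of arrangements need not have one.

Third, the arrangement of~\cite{NP} suggests the same question on other surfaces. Is
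the number of curves bounded, in a connected transversal arrangement of smooth
rational curves without double points on a K3 surface, if the surface and the curves
are defined over a fixed number field?

\begin{thebibliography}{99}

\bibitem{Bauer}
Th.~Bauer, S.~Di~Rocco, B.~Harbourne, J.~Huizenga, A.~Lundman, P.~Pokora and
T.~Szemberg, \emph{Bounded negativity and arrangements of lines}, Int. Math. Res.
Not. (2015); arXiv:1407.2966.

\bibitem{Cassels}
J.~W.~S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc.
\textbf{14} (1976), 193--198.

\bibitem{CohenLines}
A.~Cohen, \emph{A Sylvester--Gallai result for concurrent lines in the complex
plane}, arXiv:2007.03601.

\bibitem{CohenCurves}
A.~Cohen, \emph{Sylvester--Gallai configurations on algebraic curves in \(\CC^2\)},
arXiv:2508.21241.

\bibitem{Triples}
\emph{Collinear triples, cubic curves, and long lines}, preprint, arXiv:2612.21250.

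\bibitem{CSY}
G.~Currier, J.~Solymosi and H.-H.~H. Yu, \emph{On the structure of extremal
point-line arrangements}, preprint, 2024.

\bibitem{DGOS}
Z.~Dvir, A.~Garg, R.~Oliveira and J.~Solymosi, \emph{Rank bounds for design matrices
with block entries and geometric applications}, Discrete Anal. (2018), Paper~5.

\bibitem{DSW}
Z.~Dvir, S.~Saraf and A.~Wigderson, \emph{Improved rank bounds for design matrices
and a new proof of Kelly's theorem}, Forum Math. Sigma \textbf{2} (2014), e4.

\bibitem{ElekesSzabo}
G.~Elekes and E.~Szab\'o, \emph{On triple lines and cubic curves: the orchard problem
revisited}, preprint, 2013.

\bibitem{ESS}
J.-H. Evertse, H.~P. Schlickewei and W.~M. Schmidt, \emph{Linear equations in
variables which lie in a multiplicative group}, Ann. of Math. \textbf{155} (2002),
807--836.

\bibitem{Forster}
J.~Forster, \emph{A linear lower bound on the unbounded error probabilistic
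communication complexity}, J. Comput. System Sci. \textbf{65} (2002), 612--625.

\bibitem{FK}
H.~Furstenberg and Y.~Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting
transformations}, J. Analyse Math. \textbf{34} (1978), 275--291.

\bibitem{GreenTao}
B.~Green and T.~Tao, \emph{On sets defining few ordinary lines}, Discrete Comput.
Geom. \textbf{50} (2013), 409--468.

\bibitem{Harbourne}
B.~Harbourne, \emph{Asymptotics of linear systems, with connections to line
arrangements}, arXiv:1705.09946.

\bibitem{Hirzebruch}
F.~Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in: Arithmetic
and Geometry~II, Progr. Math. \textbf{36}, Birkh\"auser, 1983, 113--140.

\bibitem{Hochman}
M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for
entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem{Kallenberg}
O.~Kallenberg, \emph{A counterexample to R.~Davidson's conjecture on line processes},
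Math. Proc. Cambridge Philos. Soc. \textbf{82} (1977), 301--307.

\bibitem{Merel}
L.~Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de
nombres}, Invent. Math. \textbf{124} (1996), 437--449.

\bibitem{NP}
B.~Naskr\k{e}cki and P.~Pokora, \emph{A \((24_4,32_3)\)-configuration on the Schur
quartic with logarithmic Chern slope \(14/5\)}, arXiv:2607.07898.

\bibitem{Sommese}
A.~J. Sommese, \emph{On the density of ratios of Chern numbers of algebraic
surfaces}, Math. Ann. \textbf{268} (1984), 207--221.

\bibitem{TaoVu}
T.~Tao and V.~Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{Toth}
C.~D. T\'oth, \emph{The Szemer\'edi--Trotter theorem in the complex plane},
Combinatorica \textbf{35} (2015), 95--126.

\end{thebibliography}

\end{document}
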